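\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Four}{\mathsf{Four}}
\newcommand{\sw}{\on{sw}}
\newcommand{\rk}{\on{rk}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\RHom}{\on{RHom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\End}{\on{End}}
\newcommand{\perf}{{\on{perf}}}

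\title{Invertible kernels on the line in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section*{Introduction}

\ssec{What is done in this paper}

We classify the $\ell$-adic integral transforms in one variable that can be inverted. This can be understood
in two ways: the transform may be an equivalence of categories, or it may act on functions over finite fields by operators that are
approximately unitary. In both cases the Fourier transform turns out to be the only source of non-obvious examples.

\sssec{}

Let $k=\overline\BF_p$, and let $D(X)$ be the bounded derived category of constructible $\overline{\mathbb Q}_\ell$-sheaves on a
$k$-variety $X$. An object $K\in D(X\times Y)$ defines a functor
$$\Phi_K:D(X)\to D(Y),\quad F\mapsto (\on{pr}_2)_!(\on{pr}_1^*F\otimes K).$$

For $X=Y=\BA^1$ one knows three kinds of equivalences of this form, besides the shifts.

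\medskip

\noindent{\bf (i)} The Fourier--Deligne transform, with kernel $\CL_\psi(xy)[1]$.

\smallskip

\noindent{\bf (ii)} Tensor product with a lisse sheaf of rank one.

\smallskip

\noindent{\bf (iii)} A change of variable $y=ax^{p^m}+b$, with $a\neq 0$ and $m\in \BZ$.

\sssec{}

Are there any others? For D-modules in characteristic zero, the corresponding question asks for the Picard group of the first Weyl
algebra. It was answered by Dixmier \cite{Di}, who found generators for the automorphism group, and Stafford \cite{St}, who showed that every invertible bimodule
comes from an automorphism. Their arguments take place inside the algebra, which has no $\ell$-adic counterpart.

\medskip

We show that (i)--(iii) and the shifts generate the group of invertible kernels, for every $p$. More generally,
Theorem \ref{t:ff} lists all fully faithful functors $\Phi_K$ between affine curves. Theorem \ref{t:amalgam} gives the relations: modulo shifts,
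the group is an amalgamated product, as in the theorem of Jung and van der Kulk on automorphisms of the plane.

\ssec{The case of trace functions}

\sssec{}

Let $P$ be a simple perverse sheaf on $\BA^2$, defined over $\BF_q$ and pure of weight $1$. Its Frobenius traces
at the $\BF_{q^n}$-points form a square matrix $M_n$ of size $q^n$. We ask when
\begin{equation} \label{e:unitary}
\|M_nM_n^*-1\|^2=o(q^n),\quad n\to\infty,
\end{equation}
where $\|-\|$ is the Hilbert--Schmidt norm, so that $\|1\|^2=q^n$.

\medskip

This condition allows many more examples. It holds for the kernel $q^{-1/2}\chi(x-y)$, where $\chi$ is a non-trivial multiplicative character,
and for the Hankel kernels $q^{-1/2}\on{Kl}_m(xy)$, where $\on{Kl}_m$ is the normalized Kloosterman sum.

\sssec{}

Theorem \ref{t:unitary} says that, up to a finite extension of $\BF_q$, the kernels satisfying \eqref{e:unitary} are exactly those obtained from the diagonal by Fourier transforms, M\"obius transformations,
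powers of Frobenius, and twists by rank one sheaves that may now be ramified. This can be compared with the Noether--Castelnuovo theorem on the Cremona group.
It follows that the left-hand side of \eqref{e:unitary} is then bounded.

\ssec{Relation to earlier work}

\sssec{}

Automorphisms of Weyl algebras are studied through their kernels in \cite{BK}. Kernels over finite fields
are treated as morphisms in \cite{Ko}, and as operators on trace functions in \cite{FKM}.
We have not seen the two classifications above formulated as conjectures, and we know of no earlier answer to either.
We do not treat projective curves or higher dimensions.

\sssec{}

Our method descends from Katz's algorithm for rigid local systems \cite{Ka2}, in the form given to it by Deligne and by Arinkin
(see \cite{Ar}). The averaging over local constituents and the division into cases in Sect.~\ref{s:lower} are theirs. In the
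$\ell$-adic setting their local estimate requires $p$ to exceed the rank; we use in its place an inequality of Bushnell and Henniart \cite{BH}.

\medskip

That algorithm simplifies a single sheaf, by operations that depend on the sheaf. A kernel is a family of sheaves, and we need one
sequence of operations that simplifies all its members. For an equivalence, we show that this follows once a single
member has been made punctual by equivalences. Under \eqref{e:unitary} we proceed differently: we read the operations off one member,
and use its orthogonality to the others to prove that \emph{their} rank drops.

\ssec{Contents}

\sssec{}

The theorems are stated in Sect.~\ref{s:statements}. Sect.~\ref{s:local} contains the estimate on conductors, and Sect.~\ref{s:lower} applies
it to a pair of orthogonal local systems.

\sssec{}

In Sect.~\ref{s:exc} we classify the exceptional objects on an affine curve, and in Sect.~\ref{s:inv} we deduce
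Theorems \ref{t:ff} and \ref{t:amalgam}.

\sssec{}

Sect.~\ref{s:families} treats orthogonal families, and Sect.~\ref{s:unitary} proves Theorem \ref{t:unitary}.

\ssec{Conventions and notation}

\sssec{}

We fix $\ell\neq p$ and an isomorphism of $\Lambda:=\overline{\mathbb Q}_\ell$ with $\mathbb C$, to which all weights refer.
We use the theory of weights as in \cite{De1} and \cite{BBD}. Verdier duality is denoted by $\BD$.

\medskip

Curves called $X$ or $Y$ are smooth and connected over $k$, and $\overline X$ is the smooth completion of $X$. Points are $k$-points, and ``almost all''
means all but finitely many. The skyscraper sheaf at $x$ is $\delta_x$. The category $D(X)$ depends only on the perfection $X_\perf$.

\sssec{}

A \emph{local system} on a curve is a lisse sheaf $L$ on some dense open subset. We write $j_*L$ for its underived direct image to the curve,
and $L_s$ for the corresponding representation of the inertia group $I_s$ at a point $s$ of the completion.
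The simple perverse sheaves on a curve are the $\delta_x$ and the $j_*L[1]$ with $L$ irreducible. By their \emph{rank} we mean
$0$ and $\rk L$, respectively.

\section{Statement of the results} \label{s:statements}

This section formulates the three theorems, whose proofs occupy the rest of the paper.

\ssec{Fully faithful functors}

\sssec{}

We write $K'\circ K$ for the composition of kernels, so that $\Phi_{K'\circ K}\simeq \Phi_{K'}\circ \Phi_K$, and we often use the same
symbol for a kernel and its functor. The fiber $K|_{x\times Y}=\Phi_K(\delta_x)$ is denoted by $K_x$.

\medskip

Fix a non-trivial character $\psi$ of $\BF_p$, and let $\Four$ be the kernel $\CL_\psi(xy)[1]$. It is invertible and exact for the perverse
t-structure, and its square is the change of variable $y\mapsto -y$. The same holds with parameters, and over a finite field
$\Four$ preserves purity; see \cite{KL}.

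\medskip

For an open embedding $g:X_\perf\to Y_\perf$ over $k$ and a rank one lisse sheaf $N$ on $X$, let $K_{g,N}$ be the direct image of $N$
along the graph of $g$. It defines the fully faithful functor $g_!(N\otimes -)$. We set $T_N:=K_{\on{id},N}$.
A kernel on $\BA^1\times \BA^1$ will be called \emph{elementary} if it is a composition of copies of $\Four$ and of kernels $T_N$.

\begin{thm} \label{t:ff}
Let $X$ and $Y$ be affine curves and $K\in D(X\times Y)$. The functor $\Phi_K$ is fully faithful if and only if
$$K\simeq \Psi\circ K_{g,N}[n]$$
for some $g$, $N$ and $n\in \BZ$, where $\Psi$ is elementary if $Y=\BA^1$, and is the identity if $Y\not\simeq \BA^1$.
\end{thm}

An open embedding of $\BA^1_\perf$ into itself is an automorphism $x\mapsto ax^{p^m}+b$. Hence:

\begin{cor} \label{c:ff}
Every fully faithful functor $\Phi_K:D(\BA^1)\to D(\BA^1)$ is an equivalence, and is t-exact up to a shift.
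\end{cor}

\sssec{}

Let $\bB$ be the group of isomorphism classes of kernels $K_{g,N}$ on $\BA^1\times \BA^1$. Let $\bC\subset \bB$ be the subgroup on
which $N$ has Swan conductor at most $2$ at infinity.

\begin{thm} \label{t:amalgam}
The set $\bA:=\bC\,\sqcup\, (\bC\circ \Four\circ \bC)$ is a group, and the group of isomorphism classes of invertible kernels on $\BA^1\times \BA^1$ is
$$\BZ\times (\bA*_{\bC}\bB),$$
where $\BZ$ is generated by the shift.
\end{thm}

\ssec{Approximately unitary kernels}

\sssec{} \label{sss:moves}

We consider three \emph{moves} on simple perverse sheaves $P$ on $\BA^1_x\times \BA^1_y$. All of them act in the variable $y$.

\smallskip

\noindent(F) Apply the Fourier transform.

\smallskip

\noindent(T) Tensor with a rank one local system of finite order on the $y$-line.

\smallskip

\noindent(M) Take the direct image under an automorphism of $\BP^1_\perf$, that is, a M\"obius transformation composed with $y\mapsto y^{p^m}$, $m\in \BZ$.

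\smallskip

In (T) and (M) one performs the operation over a dense open subset of the $y$-line, and then takes the intermediate extension. These two moves are allowed
when the support of $P$ is not contained in a line $y=\on{const}$. Each move can be undone by moves. They are defined in the same way for simple perverse sheaves on
the $y$-line alone, where (T) and (M) require positive rank.

\begin{thm} \label{t:unitary}
Let $P$ be a geometrically simple perverse sheaf on $\BA^2_{\BF_q}$, pure of weight $1$. Let $M_n$ be the matrix whose
$(x,y)$-entry is the trace of Frobenius on $P$ at $(x,y)\in \BF_{q^n}^2$. The following are equivalent:

\smallskip

\noindent{\em(a)} After a finite extension of $\BF_q$, we have $\|M_nM_n^*-1\|^2=o(q^n)$.

\smallskip

\noindent{\em(b)} Over $k$, the sheaf $P$ is obtained by a sequence of moves from the sheaf $\Lambda[1]$ on the diagonal.

\smallskip

\noindent{\em(c)} After a finite extension of $\BF_q$, there are unitary matrices $U_n$ with $\|M_n-U_n\|=O(1)$.
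\end{thm}

\section{An estimate on conductors} \label{s:local}

Here $I$ is the absolute Galois group of $k(\!(t)\!)$. Representations of $I$ are continuous and finite-dimensional,
and we assume that their irreducible constituents have finite image.

\ssec{Slopes and conductors: recollections}

\sssec{}

A representation $M$ has $\dim M$ slopes $\mu\geq 0$, counted with multiplicity. Their sum is the integer
\begin{equation} \label{e:swan}
\sw(M)=\int_0^\infty \dim(M/M^{I^u})\,du,
\end{equation}
where $I^u$ is the ramification filtration in the upper numbering. An irreducible representation has a single slope, which is positive
if the dimension is at least $2$. If two irreducible representations have different slopes, every slope of their tensor product is the larger of the two.

\medskip

We put $a(M):=\sw(M)+\dim(M/M^I)$. For $M\neq 0$ and $V$ irreducible, set
$$d(V,M):=\frac{a(M\otimes V^\vee)}{\dim M\cdot \dim V},\qquad b(M):=\frac{1}{\dim M}\sum_\mu \max(1,\mu).$$
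Since taking invariants is left exact, $a$ does not increase under semisimplification. So, with $W$ running over the Jordan--H\"older factors of $M$,
\begin{equation} \label{e:average}
d(V,M)\geq \sum_W \frac{\dim W}{\dim M}\, d(V,W),\qquad b(M)=\sum_W \frac{\dim W}{\dim M}\, b(W).
\end{equation}

\sssec{}

We shall use the following case of \cite[Theorem AS]{BH}.

\begin{thm}[Bushnell--Henniart] \label{t:BH}
Let $\sigma$ be an irreducible representation of the Weil group of a non-archimedean local field. Assume that $\sw(\sigma\otimes\eta)\geq \sw(\sigma)$
for every character $\eta$. Then
$$\sw(\sigma\otimes \sigma^\vee)\geq \tfrac12\dim(\sigma)\cdot\sw(\sigma).$$
\end{thm}

The same statement follows for an irreducible representation $V$ of $I$. Indeed, the finite Galois extension cut out by $V$ descends to a totally
ramified Galois extension of some $\BF_q(\!(t)\!)$, and every character of the Weil group of this field has finite order on $I$.

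\sssec{} \label{sss:KG}

We also need the Katz--Gabber extension theorem \cite[Sect. 1]{Ka1}: for distinct points $s,s'\in \BP^1$, any representation of $I_s$ with finite image
comes from a lisse sheaf on $\BP^1-\{s,s'\}$ that has finite monodromy and is tame at $s'$. Recall, finally, the Grothendieck--Ogg--Shafarevich formula
\begin{equation} \label{e:GOS}
\chi(\BP^1,j_*L)=2\rk L-\sum_{s\in \BP^1}a(L_s).
\end{equation}

\begin{lem} \label{l:even}
For $V$ irreducible, $a(V\otimes V^\vee)$ is even.
\end{lem}

\begin{proof}
Extend $V$ to a sheaf $L$ as above. The sheaf $L\otimes L^\vee$ is orthogonally self-dual. By Poincar\'e duality, the groups $H^0$ and $H^2$ of $j_*(L\otimes L^\vee)$
are dual, and $H^1$ is symplectic. So the Euler characteristic is even. The term of \eqref{e:GOS} at the tame point $s'$ is the dimension
of a conjugacy class in a general linear group, and is even as well.
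\end{proof}

\ssec{The estimate}

\begin{prop} \label{p:local}
Let $V$ be irreducible of dimension at least $2$. There is a character $\eta$, depending only on $V$, such that for all $M\neq 0$:

\smallskip

\noindent{\em(a)} We have $d(V,M)\geq 1$, with strict inequality if $V$ is not a constituent of $M$.

\smallskip

\noindent{\em(b)} If $d(V,M)<2$, then $b(M\otimes \eta)\leq d(V,M)$.

\smallskip

\noindent{\em(c)} If $d(V,M)\leq 2$ and $V$ is not a constituent of $M$, then $b(M\otimes \eta)<d(V,M)$.
\end{prop}

The proof has three steps.

\sssec{Step 1}

Choose $\eta$ to minimize $\sw(V\otimes\eta)$. Twisting $V$ and $M$ by $\eta$ does not change $d(V,M)$, so we may take $\eta=1$.
Let $\rho$ and $\lambda$ be the dimension and the slope of $V$. Then $\rho\lambda$ is a positive integer, and Theorem \ref{t:BH} gives
\begin{equation} \label{e:dVV}
d(V,V)\geq 1+\frac\lambda2-\frac1{\rho^2}\geq 1+\frac1{2\rho}-\frac1{\rho^2}\geq 1.
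\end{equation}

Let $W$ be irreducible. By Clifford theory, the restrictions of $V$ and $W$ to the normal subgroup $I^u$ are either disjoint or have
proportional characters. Hence
$$\frac{\dim \Hom_{I^u}(V,W)}{\rho\dim W}\leq \frac{\dim \End_{I^u}(V)}{\rho^2}.$$
From \eqref{e:swan} we get, for $W\not\simeq V$,
\begin{equation} \label{e:dVW}
d(V,W)=1+\frac{\sw(W\otimes V^\vee)}{\rho\dim W}\geq 1+\frac{\sw(V\otimes V^\vee)}{\rho^2}>d(V,V).
\end{equation}
Together with \eqref{e:average}, this proves (a).

\sssec{Step 2}

Under the hypothesis of (b) or (c), formulas \eqref{e:average} and \eqref{e:dVW} give $d(V,V)<2$. By Lemma \ref{l:even},
this improves to $d(V,V)\leq 2-2/\rho^2$. Then \eqref{e:dVV} forces $\lambda<2$, and so $\lambda\leq 2-1/\rho$.
Using \eqref{e:dVV} again,
$$d(V,V)-\lambda\geq 1-\frac\lambda2-\frac1{\rho^2}\geq \frac1{2\rho}-\frac1{\rho^2}\geq 0.$$
Thus $d(V,V)\geq \max(1,\lambda)=b(V)$.

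\sssec{Step 3}

Let $W\not\simeq V$ be irreducible of slope $\mu$. If $\mu\leq \lambda$, then
$$d(V,W)>d(V,V)\geq b(V)\geq b(W).$$
If $\mu>\lambda$, then $d(V,W)=1+\mu>b(W)$. Points (b) and (c) now follow from \eqref{e:average}. \qed

\section{Lowering the rank} \label{s:lower}

We show that the rank of a local system can be lowered by moves read off from another one that is orthogonal to it.
All local monodromies are assumed to have constituents with finite image. By Grothendieck's monodromy theorem, this is automatic for sheaves
defined over a finite field.

\ssec{The effect of the moves: recollections}

\sssec{} \label{sss:rank one}

Suppose we are given characters $\eta_s$ of $I_s$, $s\in \BP^1$, of finite order and almost all trivial. There is a rank one local system $N$ of finite order with
$N_s\simeq \eta_s$ for all $s\in \BA^1$, and with $N_\infty\otimes \eta_\infty^{-1}$ tame.

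\medskip

To construct it, apply Sect.~\ref{sss:KG} to each non-trivial $\eta_s$, $s\in \BA^1$, with $s'=\infty$.
Tensor the results with the $p$-primary part of an extension of $\eta_\infty$, which is lisse on $\BA^1$.

\sssec{}

Let $M$ be an irreducible local system of rank $r$ on $\BA^1$. For almost all $z$, the Swan conductor of $M\otimes \CL_\psi(zy)$ at infinity is
$r\cdot b(M_\infty)$. Computing the Euler characteristic of the stalk at $z$, we get
\begin{equation} \label{e:rank Four}
\rk \Four(j_*M[1])=\sum_{s\in \BA^1}a(M_s)+r\,\bigl(b(M_\infty)-1\bigr).
\end{equation}

\sssec{} \label{sss:MC}

Assume that this rank is positive, and let $\CL_\kappa$ be a non-trivial Kummer sheaf. Apply to $j_*M[1]$ the move (F), the move (T) with $\CL_\kappa^{-1}$, and (F) again.
Up to $z\mapsto -z$, the result is the middle convolution of $M$ with $\CL_\kappa$. Its rank is the dimension of
$$H^1\bigl(\BP^1,j_*(M\otimes \CL_\kappa(z-y))\bigr)$$
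for general $z$; see \cite[Sects. 2.8 and 2.10]{Ka2}.

\ssec{Orthogonal pairs}

\sssec{}

Let $L$ and $L'$ be local systems on $\BP^1$. We say that $L'$ \emph{departs from $L$ at $s_0$} if one of the following holds:

\smallskip

\noindent$(\alpha)$ $L'$ is ramified at $s_0$, and $L$ is not.

\smallskip

\noindent$(\beta)$ $L'_{s_0}$ has a constituent $V$ of dimension at least $2$ that is not a constituent of $L_{s_0}$.

\smallskip

\noindent$(\gamma)$ $L'_{s_0}$ has a constituent $V$ of dimension $1$ such that all slopes of $L_{s_0}\otimes V^{-1}$ are at least $1$.

\begin{prop} \label{p:lower}
Given $L'$ and $s_0$, there is a finite list of sequences of moves with the following property. Let $L$ be an irreducible local system of rank $r$ such that
$$\chi\bigl(\BP^1,j_*(L\otimes L'^\vee)\bigr)=0,$$
and such that $L'$ departs from $L$ at $s_0$. Then some sequence in the list takes $j_*L[1]$ to a simple perverse sheaf of rank less than $r$.
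\end{prop}

\ssec{Proof of Proposition \ref{p:lower}}

\sssec{Step 1}

Put
$$e_s:=\frac{a(L_s\otimes L'^\vee_s)}{r\cdot \rk L'}.$$
By \eqref{e:GOS}, we have $\sum_s e_s=2$. The number $e_s$ is at least the average of $d(V,L_s)$ over the
Jordan--H\"older factors $V$ of $L'_s$, weighted by dimension.

\medskip

Among these factors and the trivial character, choose $V_s$ so as to minimize $d_s:=d(V_s,L_s)$. Then $d_s\leq e_s$, so
$$d:=\sum_s d_s\leq 2.$$

Suppose that $d=2$. Then $d_{s_0}=e_{s_0}$, so every constituent of $L'_{s_0}$ attains the minimum. Moreover, $(\alpha)$ does not hold, since it
gives $d_{s_0}=0<e_{s_0}$. In this case we take for $V_{s_0}$ the constituent $V$ from $(\beta)$ or $(\gamma)$.

\medskip

The representation $V_s$ is trivial wherever $L'$ is unramified. So, for a given $L'$, there are finitely many possible collections $(V_s)$.
The moves below depend only on this collection, on $s_0$, and on which case occurs.

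\sssec{Step 2}

We first treat three cases in which there is a distinguished point.

\smallskip

\noindent(1) We have $d<2$, and $\dim V_s\geq 2$ for some $s$. This $s$ is distinguished.

\smallskip

\noindent(2) We have $d=2$, and $V_{s_0}$ is as in $(\beta)$. The point $s_0$ is distinguished.

\smallskip

\noindent(3) We have $d=2$, and $V_{s_0}$ is as in $(\gamma)$. The point $s_0$ is distinguished.

\smallskip

Move the distinguished point to $\infty$. By Proposition \ref{p:local}(a), we have $d_\infty\geq 1$ in case (1) and $d_\infty>1$ in case (2).
In case (3) we have $d_\infty\geq 2$, so $d_\infty=2$ and all slopes of $L_\infty\otimes V_\infty^{-1}$ equal $1$.
In each case $d_s<1$ for $s\neq\infty$, and so these $V_s$ are characters, again by Proposition \ref{p:local}(a).

\medskip

Set $\eta_s:=V_s^{-1}$ for $s\neq \infty$. In cases (1) and (2), let $\eta_\infty$ be the character attached to $V_\infty$ by Proposition \ref{p:local}.
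In case (3), let $\eta_\infty:=V_\infty^{-1}$. Take $N$ as in Sect.~\ref{sss:rank one}. By \eqref{e:rank Four},
$$\rk \Four\bigl(j_*(L\otimes N)[1]\bigr)=r\,\bigl(d-1+b(L_\infty\otimes \eta_\infty)-d_\infty\bigr).$$
This is less than $r$: in case (1) by Proposition \ref{p:local}(b), in case (2) by Proposition \ref{p:local}(c), and in case (3) because it is zero.

\sssec{Step 3}

In the remaining case $d<2$ and all the $V_s$ are characters. Move to $\infty$ a point at which $V_s$ is trivial. Take $N$ as in Sect.~\ref{sss:rank one}
for $\eta_s=V_s^{-1}$, and set $M:=L\otimes N$. The character $N_\infty$ is tame.

\medskip

If $N_\infty$ is trivial, then $\chi(\BP^1,j_*M)=r(2-d)>0$. So the irreducible local system $M$ is constant, and its Fourier transform has rank zero.
More generally, we are done whenever $\Four(j_*M[1])$ has rank zero.

\medskip

Otherwise, choose $\kappa\neq 1$ so that $\CL_\kappa(z-y)$ has monodromy $N_\infty^{-1}$ at $y=\infty$. For general $z$, the local system
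$M\otimes \CL_\kappa(z-y)$ has conductor $rd_s$ at each $s\neq z$. At $z$ it has conductor $r$, and no invariants or coinvariants. Hence the $H^0$ and $H^2$
of its extension to $\BP^1$ vanish. By Sect.~\ref{sss:MC} and \eqref{e:GOS}, three more moves produce a sheaf of rank
$$rd+r-2r=r(d-1)<r.$$
\qed

\section{Exceptional objects} \label{s:exc}

Let $Y$ be an affine curve. An object $F\in D(Y)$ is \emph{exceptional} if $\RHom(F,F)=\Lambda$. In this section we find all such objects.

\ssec{Extensions on an affine curve}

\sssec{}

For $F,G\in D(Y)$, Verdier duality gives
\begin{equation} \label{e:RHom}
\RHom(F,G)^*\simeq R\Gamma_c(Y,F\otimes \BD G).
\end{equation}
In particular, for local systems $L$ and $L'$,
\begin{equation} \label{e:Ext}
\Ext^i(j_*L[1],j_*L'[1])^*\simeq H_c^{2-i}(Y,j_*L\otimes j_*L'^\vee)(1).
\end{equation}

Let $u:Y\to \overline Y$ be the inclusion, and write $\bar j_*=u_*j_*$. There is an exact sequence
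\begin{equation} \label{e:Q}
0\to u_!(j_*L\otimes j_*L'^\vee)\to \bar j_*(L\otimes L'^\vee)\to Q\to 0,
\end{equation}
with $Q$ punctual. The stalk $Q_s$ is $(L\otimes L'^\vee)^{I_s}$ for $s\notin Y$, and is the quotient of this space by
$L^{I_s}\otimes (L'^\vee)^{I_s}$ for $s\in Y$.

\begin{lem} \label{l:hereditary} \hfill

\noindent{\em(a)} For perverse sheaves $F,G$ on $Y$ we have $\Ext^i(F,G)=0$ for $i\geq 2$.

\smallskip

\noindent{\em(b)} The form $\langle F,G\rangle:=\chi(\RHom(F,G))$ is symmetric.
\end{lem}

\begin{proof}
In (a) we may take $F$ and $G$ simple. If one of them is punctual, the claim is clear from \eqref{e:RHom}. Otherwise we use \eqref{e:Ext}:
the sheaf $j_*L\otimes j_*L'^\vee$ has no punctual sections, so its $H^0_c$ vanishes on the affine curve $Y$.

\medskip

For (b), choose a dense open $U\subset Y$ on which $F$ and $G$ have lisse cohomology sheaves. The number $\chi_c(U,F\otimes \BD G)$ is symmetric
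in $F$ and $G$, because a lisse sheaf and its dual have the same rank and the same Swan conductors. A point $s\in Y-U$ contributes
$\chi(F_s)\chi((\BD G)_s)$ to \eqref{e:RHom}. We have $\chi((\BD G)_s)=\chi(G_s)$, since the cohomology of $I_s$ has Euler characteristic zero.
\end{proof}

\begin{cor} \label{c:simple}
An exceptional object is a shift of a simple perverse sheaf.
\end{cor}

\begin{proof}
By Lemma \ref{l:hereditary}(a), every object is the sum of its shifted perverse cohomologies. So we may assume that our object $F$ is perverse.

\medskip

Suppose there is an exact sequence $0\to A\to F\to B\to 0$ with $A,B\neq 0$. Since $\End(F)=\Lambda$, we have $\Hom(B,A)=0$ and
$\Ext^1(B,A)\neq 0$. By Lemma \ref{l:hereditary}(a), the group $\Ext^1(A,B)$ is a quotient of $\Ext^1(F,F)=0$. Hence
$\langle B,A\rangle<0\leq \langle A,B\rangle$, which contradicts Lemma \ref{l:hereditary}(b).
\end{proof}

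\ssec{The classification}

\begin{prop} \label{p:exc}
Let $F$ be an exceptional perverse sheaf on $Y$ that is not a skyscraper. Then $Y\simeq \BA^1$, and:

\smallskip

\noindent{\em(a)} We have $F=L[1]$, where $L$ is lisse on $\BA^1$ and $L_\infty$ is irreducible with finite image.

\smallskip

\noindent{\em(b)} There is an elementary kernel $\Psi$ such that $\Psi(F)$ is a skyscraper.
\end{prop}

\begin{proof}
By Corollary \ref{c:simple}, we have $F=j_*L[1]$ with $L$ irreducible, of rank $r$, say. Take $L'=L$ in \eqref{e:Q}. By \eqref{e:Ext}, the first term has no $H^1$. Therefore
$$H^1(\overline Y,\bar j_*(L\otimes L^\vee))=0\quad \text{and}\quad \dim H^0(Q)\leq \dim \End(L)=1.$$
The constant sheaf is a summand of $L\otimes L^\vee$, so $\overline Y$ has genus zero.

\medskip

The identity of $L$ gives a non-zero element of $Q_s$ for each $s\notin Y$, and for each $s\in Y$ at which $L$ is ramified.
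So $Y\simeq\BA^1$, the sheaf $L$ is lisse on it, and $\End(L_\infty)=\Lambda$.

\medskip

Wild inertia acts on $L_\infty$ through a finite group. Let $\tau\in I_\infty$ lift a topological generator of the tame quotient.
Some positive power of $\tau$ commutes with this finite group, hence with the image of $I_\infty$, and so acts by a scalar. Thus the projective image of $I_\infty$ is finite.
The determinant of $L$ has finite order, because the abelianization of $\pi_1(\BA^1)$ is a pro-$p$ group. So $L_\infty$ has finite image, and
is therefore irreducible. This proves (a).

\medskip

We prove (b) by induction on $r$. For $r=1$, take $\Psi=\Four\circ T_{L^{-1}}$. Let $r\geq 2$.
We have seen that $\chi(\BP^1,\bar j_*(L\otimes L^\vee))=2$, so \eqref{e:GOS} gives
$$d(L_\infty,L_\infty)=2-2/r^2<2.$$
By Proposition \ref{p:local}(b) and Sect.~\ref{sss:rank one}, there is a rank one lisse sheaf $N$ on $\BA^1$ with $b((L\otimes N)_\infty)<2$.
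The perverse sheaf $\Four\circ T_N(F)$ is again exceptional, and by \eqref{e:rank Four} its rank is less than $r$.
\end{proof}

\section{Proofs of the theorems on invertible kernels} \label{s:inv}

We first describe the functors that take one skyscraper to a skyscraper, and then apply Proposition \ref{p:exc}.

\ssec{Proof of Theorem \ref{t:ff}}

\begin{prop} \label{p:points}
Let $X,Y$ be affine curves, and let $\Phi_K:D(X)\to D(Y)$ be fully faithful. If $K_{x_0}$ is a shifted skyscraper for one point $x_0$, then $K\simeq K_{g,N}[n]$
for some $g,N,n$.
\end{prop}

\sssec{}

This implies the theorem. Indeed, the ``if'' direction is clear. Conversely, if $\Phi_K$ is fully faithful, then $K_{x_0}$ is exceptional. By Corollary \ref{c:simple} and Proposition \ref{p:exc}, it is a shifted
skyscraper, or $Y\simeq \BA^1$ and it becomes one after we compose $K$ with an elementary kernel. The inverse of an elementary kernel is elementary.

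\medskip

It remains to prove the proposition.

\sssec{Step 1}

The objects $K_x$ are exceptional, and $\RHom(K_x,K_{x'})=0$ for $x\neq x'$. A non-zero lisse sheaf on $Y$ is not orthogonal to a skyscraper.
By Proposition \ref{p:exc}(a), we get
$$K_x\simeq \delta_{f(x)}[n_x]$$
for an injective map $f:X(k)\to Y(k)$.

\medskip

The graph of $f$ is the set of points where $K$ has a non-zero stalk, so it is constructible. Its closure has exactly one component of dimension one.
The completed normalization of this component maps to $\overline X$ and to $\overline Y$ by generically injective maps, which are therefore purely inseparable.
We use them to identify $\overline X_\perf$ with $\overline Y_\perf$, and we omit perfections from the notation.

\medskip

There is now a dense open $U\subset X\cap Y$ on which $f$ is the identity, and over which $K$ is a shift of a rank one lisse sheaf $N$ on the diagonal. We may assume that
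the shift is zero. If $v:U\to X$ and $w:U\to Y$ are the inclusions, then
$$\Phi_K(v_!F)\simeq w_!(F\otimes N),\quad F\in D(U).$$

\sssec{Step 2}

Let $s\in X-U$, so that $f(s)\in Y-U$. For $F$ lisse on $U$ we have $\RHom(\delta_s,v_!F)\simeq R\Gamma(I_s,F)[-1]$.
Full faithfulness gives
$$R\Gamma(I_s,F)\simeq R\Gamma(I_{f(s)},F\otimes N)[-n_s].$$
Taking $F=\Lambda$, we see that $N$ is unramified at $f(s)$ and that $n_s=0$.

\medskip

Suppose that $f(s)\neq s$. By Riemann--Roch, there is a function $h$ on the complete curve whose only pole is at $f(s)$ and has order prime to $p$.
For $F=\CL_\psi(h)$ the left-hand side is non-zero and the right-hand side is zero. So $f(s)=s$.

\sssec{Step 3}

We have shown that $X\subset Y$ and that $N$ extends to a lisse sheaf on $X$. Moreover, $K$ is the direct image from the diagonal of a sheaf $N'$ on $X$,
which has one-dimensional stalks and agrees with $N$ on $U$.

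\medskip

If the map $N'\to v_*v^*N'=N$ vanishes at a point $s$, then $\delta_s$ is a direct summand of $N'$. This is impossible: the object $\Phi_K(\Lambda)$ is the extension of $N'$
by zero, and its endomorphism algebra is $\Lambda$. So $N'\simeq N$. \qed

\ssec{Proof of Theorem \ref{t:amalgam}}

\sssec{}

Let $\bG$ be the group generated by $\bB$ and $\Four$. Its elements are t-exact, so by Theorem \ref{t:ff} the group of invertible kernels is $\BZ\times \bG$.
We study $\bG$ through its action on isomorphism classes of exceptional perverse sheaves.

\medskip

By Proposition \ref{p:exc}(a), such a sheaf is a skyscraper, or is lisse with a rank $r$ and a single slope $\lambda$ at infinity. These two numbers are unchanged by
automorphisms of $\BA^1_\perf$. If $\lambda\leq 1$, the Fourier transform is a skyscraper, by \eqref{e:rank Four}. If $\lambda>1$, then \eqref{e:rank Four}, applied to the sheaf and to its transform,
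shows that $\Four$ acts by
\begin{equation} \label{e:r lambda}
(r,\lambda)\mapsto \Bigl(r(\lambda-1),\ \frac{\lambda}{\lambda-1}\Bigr).
\end{equation}

\sssec{}

Let $E_0$ consist of the skyscrapers and of the lisse objects with $r=1$ and $\lambda\leq 2$. It is preserved by $\bC$ and by $\Four$.
An element of $\bB$ that preserves $E_0$ lies in $\bC$, as one sees by applying it to $\Lambda[1]$.

\medskip

Let $\Psi\in \bG$ preserve $E_0$. If $\Psi(\delta_0)$ is a skyscraper, then $\Psi\in \bB$ by Proposition \ref{p:points}, and so $\Psi\in \bC$. Otherwise
$\Psi(\delta_0)\simeq T_N\circ \Four(\delta_0)$ with $T_N\in \bC$, and the previous case gives $\Psi\in T_N\circ \Four\circ \bC$.
Thus $\bA$ is the stabilizer of $E_0$. In particular, it is a group, and $\bA\cap \bB=\bC$.

\sssec{}

Let $E_1$ be the set of lisse exceptional perverse sheaves with $\lambda>2$, and $E_2$ the set of those with $r>1$ and $\lambda\leq 2$. These sets are disjoint and are preserved by $\bC$.
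By \eqref{e:r lambda}, every element of $\bA-\bC$ maps $E_1$ into $E_2$; in particular, both sets are non-empty. Every element of $\bB-\bC$ maps $E_2$ into $E_1$.

\medskip

So an alternating product of an odd number of elements of $\bA-\bC$ and $\bB-\bC$ is not the identity. Since $\bC$ has infinite index in $\bB$, an
alternating product of positive even length is conjugate, by an element of $\bB$, to one of odd length. Hence the surjection $\bA*_\bC\bB\to \bG$ is injective. \qed

\section{Orthogonal families} \label{s:families}

This section contains the geometric part of Theorem \ref{t:unitary}. Throughout, $P$ is a simple perverse sheaf on $\BA^2_k$ that comes from
a pure one over a finite field. The moves preserve this property.

\ssec{The statement}

\sssec{} \label{sss:fibers}

By generic base change \cite{De2}, intermediate extension commutes with passing to the fiber over $x$, for almost all $x$. The Fourier transform commutes with passing to any fiber.
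So for almost all $x$ the object $P_x[-1]$ is perverse, and its formation commutes with a given sequence of moves.

\medskip

Suppose that $P$ has full support. Then it is the intermediate extension of $\CL[2]$, for a pure lisse sheaf $\CL$ on a dense open subset, and
$P_x[-1]=j_*L^x[1]$ for almost all $x$. Here $L^x$ denotes the restriction of $\CL$ to the fiber over $x$.
We call $P$ an \emph{orthogonal family} of rank $r=\rk\CL$ if:

\smallskip

\noindent(O1) $L^x$ is irreducible for almost all $x$.

\smallskip

\noindent(O2) $R\Gamma\bigl(\BP^1,j_*(L^x\otimes (L^{x'})^\vee)\bigr)=0$ for $(x,x')$ in a dense open subset of $\BA^2$.

\begin{thm} \label{t:families}
An orthogonal family can be taken, by a sequence of moves, to a sheaf $P'$ such that $P'_x[-1]$ is a skyscraper for almost all $x$.
All the sheaves that precede $P'$ in the sequence have full support.
\end{thm}

The proof rests on two lemmas, which are established below.

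\begin{lem} \label{l:stable}
If a move takes an orthogonal family to a sheaf with full support, then the latter is an orthogonal family.
\end{lem}

\begin{lem} \label{l:departs}
For an orthogonal family there are points $x'$ and $s_0$, and infinitely many points $x$, such that the vanishing in {\em(O2)} holds for $(x,x')$ and $L^{x'}$ departs from $L^x$ at $s_0$.
\end{lem}

\sssec{Proof of Theorem \ref{t:families}}

Apply Proposition \ref{p:lower} with $L'=L^{x'}$ and $s_0$ as in Lemma \ref{l:departs}. The list it provides is finite, so one sequence of moves
lowers the rank of $L^x$ for infinitely many $x$. By Sect.~\ref{sss:fibers}, the same sequence lowers the generic rank of $P$.

\medskip

If the generic rank becomes zero at some stage, we stop. The shifted fibers are then simple of rank zero for almost all $x$, so they are skyscrapers.
Otherwise we conclude by Lemma \ref{l:stable} and induction on $r$. \qed

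\ssec{Proof of Lemma \ref{l:stable}}

\sssec{}

The claim is clear for (T) and (M). The move (F) takes simple perverse sheaves to simple ones, and non-isomorphic ones to non-isomorphic ones. This accounts
for (O1), and for $H^0$ and $H^2$ in (O2).

\sssec{}

For $H^1$ we need a bilinear form of the invariance of the index of rigidity \cite[Chapter 3]{Ka2}. In our situation it follows from weights.

\medskip

Let $L,L'$ be local systems over a finite field, pure of the same weight. Consider \eqref{e:Q} for $Y=\BA^1$.
By \cite[1.8.1 and 3.2.3]{De1}, the sheaf $Q$ has weights $\leq 0$, and $H^1(\BP^1,\bar j_*(L\otimes L'^\vee))$ is pure of weight $1$.
So the latter group is the weight $1$ quotient of $H^1_c(\BA^1,j_*L\otimes j_*L'^\vee)$.

\medskip

By \eqref{e:Ext}, its dimension is determined by the action
of Frobenius on $\Ext^1(j_*L[1],j_*L'[1])$. This Frobenius module is preserved by $\Four$. \qed

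\ssec{Proof of Lemma \ref{l:departs}}

\sssec{Step 1}

We can choose a dense open $T\subset \BA^1_x$, a finite set $S\subset \BP^1$, and a reduced, possibly empty, curve $Z\subset T\times \BP^1$ with the following properties.

\begin{itemize}
\item The curve $Z$ is finite and flat over $T$, is disjoint from $T\times S$, and has no component of the form $T\times\{s\}$. Its fibers $Z_x$ all have the same cardinality.
\item The sheaf $\CL$ is lisse on the complement $\Omega$ of $Z\cup (T\times S)$ in $T\times \BP^1$.
\item For each $x'\in T$, the vanishing in (O2) holds for almost all $x$.
\end{itemize}

From now on $x,x'\in T$. A given point of $\BP^1$ lies in $Z_x$ for only finitely many $x$. So if some $L^{x'}$ is ramified at a point $s_0\in Z_{x'}$, then $(\alpha)$ holds
for almost all $x$. We may therefore assume that every $L^x$ extends to a lisse sheaf on $\BP^1-S$.

\sssec{Step 2}

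Suppose that, for some $s_0\in S$, the restrictions of the $L^x_{s_0}$ to wild inertia fall into infinitely many isomorphism classes. Then among the constituents of
the various $L^x_{s_0}$ we can find $V_0,\dots,V_r$ whose restrictions to wild inertia are pairwise non-isomorphic, and which are either all of dimension at least $2$ or all of dimension $1$.

\medskip

In the first case, each $L^x_{s_0}$ omits some $V_i$, since its dimension is $r$. This gives $(\beta)$.

\medskip

In the second case, $V_i\otimes V_j^{-1}$ has slope at least $1$ for $i\neq j$. So, for irreducible $W$, at most one of the $W\otimes V_i^{-1}$ has slope less than $1$.
Hence for each $x$ there is an $i$ such that all slopes of $L^x_{s_0}\otimes V_i^{-1}$ are at least $1$. This gives $(\gamma)$.

\medskip

In both cases one index $i$ serves for infinitely many $x$. We take for $x'$ a point such that $V_i$ is a constituent of $L^{x'}_{s_0}$.

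\sssec{Step 3}

We show that no other case occurs. If it did, there would be an infinite set $T_0\subset T$ such that, at each $s\in S$, the $L^x_s$ with $x\in T_0$ are all isomorphic on wild inertia.
Choose $x'\in T_0$, and consider the lisse sheaf $\CG:=\CL\otimes \on{pr}_2^*(L^{x'})^\vee$ on $\Omega$. The function
$$\varphi(x):=\sum_{s\in S\cup Z_x}\Bigl(\sw\bigl(L^x_s\otimes (L^{x'}_s)^\vee\bigr)+r^2\Bigr)$$
is constant on $T_0$.

\medskip

By the theorem of Deligne and Laumon \cite[Th\'eor\`eme 2.1.1]{La}, the function $\varphi$ is constructible, and the extension of $\CG$ by zero is
locally acyclic over any open subset of $T$ on which $\varphi$ is constant. Since $T_0$ is infinite, it is contained in such an open subset $T'$.

\medskip

So $R^2(\on{pr}_1)_!\CG$ is lisse on $T'$. Its stalk at $x'$ is non-zero. Hence
$H^2(\BP^1,j_*(L^x\otimes (L^{x'})^\vee))\neq 0$ for all $x\in T'$, contrary to the choice of $T$. \qed

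\section{Proof of the theorem on unitary kernels} \label{s:unitary}

In Theorem \ref{t:unitary}, the implication (c) $\Rightarrow$ (a) is immediate, since (c) makes $\|M_nM_n^*-1\|$ bounded. We prove the other two.

\ssec{The implication (b) $\Rightarrow$ (c)}

\sssec{}

Enlarge $\BF_q$ so that all the moves are defined over it, with the sheaves in (T) of finite order. Normalize $\Four$ by a half Tate twist.
Starting from the diagonal, we get a sequence of perverse sheaves that are pure of weight $1$. The last one differs from $P$ by a constant twist of weight
zero, which multiplies $M_n$ by a scalar of absolute value $1$. So it suffices to check that each move preserves (c).

\medskip

The move (F) multiplies $M_n$ by a unitary matrix. The moves (T) and (M) do the same, up to a change in a bounded number of columns. So it is enough to know
that each fixed column has bounded norm, before and after such a move.

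\sssec{} \label{sss:sizes}

Let $P$ be geometrically simple and pure of weight $1$. If it has full support, then $\mathcal H^{-2}(P)$ has weights $\leq -1$, the sheaf $\mathcal H^{-1}(P)$ is punctual with weights $\leq 0$,
and there are no other cohomology sheaves. So the entries of $M_n$ are $O(q^{-n/2})$, apart from those at finitely many points, which are $O(1)$.

\medskip

If the support is a curve other than a line $y=\on{const}$, a column has a bounded number of non-zero entries, each $O(1)$. In both cases the columns have bounded norm. \qed

\ssec{The implication (a) $\Rightarrow$ (b)}

\sssec{Step 1}

We extend $\BF_q$ as in (a). The support of $P$ is not contained in a line $x=\on{const}$, for then $M_n$ would have at most one non-zero row. If the support is a curve, then
the move (F) produces a sheaf with full support and does not change $M_nM_n^*$.

\medskip

So we may assume that $P$ is the intermediate extension of $\CL[2]$, where $\CL$ is lisse and pure of weight $-1$ on a dense open $\Omega\subset \BA^2$.
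We shall verify (O1), (O2), and also:

\smallskip

\noindent(O3) There is a dense open $T\subset \BA^1$ such that $L^x\simeq L^{x'}$ for only finitely many pairs of distinct points of $T$.

\sssec{Step 2}

Choose $T$ so that $\Omega$ meets every fiber over $T$, and $\mathcal H^{-1}(P)$ vanishes over $T$. Let $R^i$ be the direct image sheaf on $T\times T$ with stalks
$$H^i_c\bigl(\Omega_x\cap \Omega_{x'},L^x\otimes (L^{x'})^\vee\bigr),$$
and let $t_i$ be its trace function over $\BF_{q^n}$. The trace function of $\CL^\vee$ is $q^n$ times the complex conjugate of that of $\CL$. By the trace formula and
Sect.~\ref{sss:sizes}, uniformly in $x,x'\in T(\BF_{q^n})$,
\begin{equation} \label{e:Gram}
(M_nM_n^*)_{x,x'}=q^{-n}\bigl(t_2(x,x')-t_1(x,x')\bigr)+O(q^{-n}).
\end{equation}

The $L^x$ are pure, hence geometrically semisimple. So the stalk of $R^2$ is pure of weight $2$ and has dimension $\dim\Hom(L^x,L^{x'})$.
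As in the proof of Lemma \ref{l:stable}, the stalk of $R^1$ is an extension of $H^1(\BP^1,j_*(L^x\otimes (L^{x'})^\vee))$, which has weight $1$, by a part of weights $\leq 0$.

\medskip

We shall use a standard consequence of \cite{De1}. If $t$ is the trace function of a non-zero lisse sheaf, pure of weight $w$, on a smooth geometrically connected
variety $W$ of dimension $e$, then
\begin{equation} \label{e:mean square}
\limsup_{n\to\infty}\ q^{-n(e+w)}\sum_{z\in W(\BF_{q^n})}|t(z)|^2\geq 1.
\end{equation}
Indeed, up to $o(1)$, the expression is a non-empty sum of $n$-th powers of numbers of absolute value $1$. Below we enlarge $\BF_q$ whenever this is needed to define $W$.

\sssec{Step 3}

Suppose that $R^2$ is generically non-zero on an irreducible curve other than the diagonal. By \eqref{e:Gram} and \eqref{e:mean square}, the entries along this curve contribute at least $q^n/2$ to
$\|M_nM_n^*-1\|^2$, for infinitely many $n$. This contradicts (a). So $R^2$ has finite support away from the diagonal, which is (O3).

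\medskip

On the diagonal, $R^2(1)$ is the direct sum of $\Lambda$ and of the part coming from the trace-free endomorphisms of $\CL$. The same argument, applied to the diagonal entries of $M_nM_n^*-1$,
shows that the second summand vanishes generically. So $\dim\End(L^x)=1$ for almost all $x$, which gives (O1).

\medskip

Finally, choose a dense open $W\subset T\times T$, disjoint from the diagonal, on which $R^2=0$ and $R^1$ is lisse with pure irreducible constituents. Let $t$ be the trace function of the
sum of the constituents of weight $1$. On $W$ the right-hand side of \eqref{e:Gram} is $-q^{-n}t+O(q^{-n})$, and the error term has bounded Hilbert--Schmidt norm.
By \eqref{e:mean square} with $e=2$ and $w=1$, condition (a) forces this sum of constituents to be zero. This gives (O2).

\sssec{Step 4}

By Theorem \ref{t:families}, a sequence of moves takes $P$ to a simple perverse sheaf $P'$ with $P'_x[-1]\simeq \delta_{f(x)}$ for almost all $x$.
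The moves can be undone on the fibers, so $f(x)=f(x')$ implies $L^x\simeq L^{x'}$, once finitely many points are discarded. By (O3), the map $f$ is generically injective.

\medskip

Thus $P'$ is the intermediate extension of a rank one local system on an irreducible curve, both of whose projections to $\BA^1$ are generically injective. Such a curve
is, generically, the graph of an automorphism of $\BP^1_\perf$. The local system is defined over a finite field, so its geometric monodromy is finite \cite[1.3.4]{De1}.

\medskip

Hence $P'$ is obtained from the diagonal by one move (T) and one move (M). Undoing the sequence that led from $P$ to $P'$, we obtain (b). \qed

\begin{thebibliography}{FKM}

\bibitem[Ar]{Ar} D.~Arinkin, \emph{Rigid irregular connections on $\BP^1$}, Compos. Math. {\bf 146} (2010), 1323--1338.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque {\bf 100} (1982).

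\bibitem[BK]{BK} A.~Belov-Kanel and M.~Kontsevich, \emph{Automorphisms of the Weyl algebra}, Lett. Math. Phys. {\bf 74} (2005), 181--199.

\bibitem[BH]{BH} C.~J.~Bushnell and G.~Henniart, \emph{Strong exponent bounds for the local Rankin--Selberg convolution}, Bull. Iranian Math. Soc. {\bf 43} (2017), no.~4, 143--167.

\bibitem[De1]{De1} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES {\bf 52} (1980), 137--252.

\bibitem[De2]{De2} P.~Deligne, \emph{Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, in: Cohomologie \'etale (SGA $4\frac12$), Lecture Notes in Math. {\bf 569}, Springer, 1977.

\bibitem[Di]{Di} J.~Dixmier, \emph{Sur les alg\`ebres de Weyl}, Bull. Soc. Math. France {\bf 96} (1968), 209--242.

\bibitem[FKM]{FKM} \'E.~Fouvry, E.~Kowalski and Ph.~Michel, \emph{On the conductor of cohomological transforms}, Ann. Fac. Sci. Toulouse Math. {\bf 30} (2021), 203--254.

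\bibitem[Ka1]{Ka1} N.~M.~Katz, \emph{Local-to-global extensions of representations of fundamental groups}, Ann. Inst. Fourier {\bf 36} (1986), no.~4, 69--106.

\bibitem[Ka2]{Ka2} N.~M.~Katz, \emph{Rigid local systems}, Ann. of Math. Studies {\bf 139}, Princeton University Press, 1996.

\bibitem[KL]{KL} N.~M.~Katz and G.~Laumon, \emph{Transformation de Fourier et majoration de sommes exponentielles}, Publ. Math. IH\'ES {\bf 62} (1985), 145--202.

\bibitem[Ko]{Ko} M.~Kontsevich, \emph{Notes on motives in finite characteristic}, in: Algebra, arithmetic, and geometry, Vol.~II, Progr. Math. {\bf 270}, Birkh\"auser, 2009, 213--247.

\bibitem[La]{La} G.~Laumon, \emph{Semi-continuit\'e du conducteur de Swan (d'apr\`es P.~Deligne)}, Ast\'erisque {\bf 82--83} (1981), 173--219.

\bibitem[St]{St} J.~T.~Stafford, \emph{Endomorphisms of right ideals of the Weyl algebra}, Trans. Amer. Math. Soc. {\bf 299} (1987), 623--639.

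\end{thebibliography}

\end{document}
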